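\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\conc}{{}^\frown}
\newcommand{\res}{\mathbin{\upharpoonright}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tm}{tm}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\wid}{wd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\title{Universality and the $\omega$-splitting number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the splitting number $\mathfrak s$ is consistently smaller than the $\omega$-splitting number $\mathfrak s_\omega$, which answers a question from the 1990s. We introduce a proper forcing with the Laver property that adds countably many sets which no ground model set splits simultaneously. Nevertheless, the ground model reals remain a splitting family in its countable support iteration. The preservation argument is built around Schilhan's notion of universal domination.
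\end{abstract}

\maketitle

\section{Introduction}

A set $y\subseteq\omega$ \emph{splits} $a\subseteq\omega$ if both $a\cap y$ and $a\setminus y$ are infinite. A family is \emph{splitting} if each infinite set is split by one of its members. It is \emph{$\omega$-splitting} if, for any countably many infinite sets, a single member splits them all. The least sizes of such families are $\mathfrak s$ and $\mathfrak s_\omega$, the latter also written $\aleph_0$-$\mathfrak s$. The second notion is the better behaved one. The families that fail it form a $\sigma$-ideal, it admits a tree dichotomy for analytic sets \cite{Spinas}, and it is what forcing arguments tend to preserve, as in Dow's analysis of Laver forcing \cite{Dow}.

Whether $\mathfrak s=\mathfrak s_\omega$ is a question usually attributed to Stepr\=ans; see \cite{KW}, \cite{Brendle} and \cite{Blass}. The earlier results known to us all point towards equality. By work of Kamburelis and W\k{e}glorz \cite{KW} (see also \cite{Brendle}), a strict inequality requires
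\[\cov(\mathcal M)\le\mathfrak s<\mathfrak s_\omega\le\mathfrak b.\]
Mildenberger, Raghavan and Stepr\=ans \cite{MRS} proved in $\ZFC$ that a closely related cardinal $\mathfrak s_{\omega,\omega}$ equals $\mathfrak s$. We show that $\mathfrak s$ and $\mathfrak s_\omega$ can differ.

\begin{thm}\label{thm:main}
Assume $\CH$. There is a proper, cardinal preserving forcing notion which forces $\mathfrak s=\aleph_1$ and $\mathfrak s_\omega=\mathfrak c=\aleph_2$.
\end{thm}

The model is a countable support iteration of a forcing $\Q$ with the following properties.
\begin{itemize}
\item $\Q$ is proper and has the Laver property (Theorems~\ref{thm:master} and~\ref{thm:laver}).
\item $\Q$ adds infinite sets $a_{j,i}$, for $j,i\in\omega$, such that no ground model set splits all of them (Theorem~\ref{thm:reap}).
\item After an iteration of $\Q$, every infinite set is still split by a ground model set (Theorem~\ref{thm:splitting}).
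\end{itemize}
Roughly speaking, a condition may switch back and forth between finitely many parallel copies of one tree of options. All but a few of the $a_{j,i}$ have to stay within a single copy, and this allows us to make them homogeneous. The few exceptions suffice to split any given set that is \emph{thin}, and every infinite set has an infinite thin subset.

The approach to preservation comes from Schilhan \cite{Schilhan}. There, a real that dominates a countable model $N$ in some relation is called \emph{universally} dominating if it still dominates a suitably chosen generic extension of $N$, for any prescribed forcing. One can then make $N$ countable, so that the generics over $N$ become available as a single object, without losing the given real. In \cite[Section 4]{Schilhan}, preservation properties are recast in similar terms. We apply this to a real $y$ that splits blocks. We first obtain a master condition for $N$ inside an extension of $N$ that $y$ still dominates, and only afterwards adapt this condition to $y$ (Theorem~\ref{thm:step}).

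Other ingredients are classical. Pure decision and fusion follow the pattern of \cite{Laver} and \cite{Mathias}. The shape of our conditions was suggested by the amoeba for Sacks forcing in \cite{LSV} and by the variable words of \cite{CS}. Limit stages are handled with interpretations as in \cite{Goldstern}, and the use of non-elementary models goes back to \cite{JS} and \cite{Shelah}.

Section 2 collects background. In Section 3 we define $\Q$ and develop its basic theory. Section 4 contains the preservation theorems, and Section 5 completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}

\subsection{Models and iterations}

A \emph{model} is a transitive set satisfying a fixed, sufficiently large finite part of $\ZFC$. Examples are the transitive collapses of countable elementary submodels of suitable $H(\theta)$, and their forcing extensions. Recall that $\Pi^1_1$ statements are absolute for models.

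A forcing has the \emph{Laver property} if for every $f\in\omega^\omega$ in the extension that is bounded by a ground model function, there is $S$ in the ground model with $|S(n)|\le 2^n$ and $f(n)\in S(n)$ for all $n$.

Given a generic filter $G$ for an iteration, we write $G_\xi$ for its restriction to the first $\xi$ steps and $G(\xi)$ for the filter on the $\xi$-th iterand. A condition $p$ belongs to $G$ iff $p(\xi)^{G_\xi}\in G(\xi)$ for all $\xi$. The quotient $\PP_\gamma/G_\beta$ consists of the $p\in\PP_\gamma$ with $p\res\beta\in G_\beta$.

\begin{fact}[Shelah, see \cite{Abraham}, {\cite[Chapter 6]{BJ}}]\label{fact:iter}
Let $\PP_\alpha$ be a countable support iteration of proper forcings with the Laver property.
\begin{enumerate}
\item $\PP_\alpha$ is proper, and $\PP_\gamma/G_\beta$ has the Laver property in $V[G_\beta]$ whenever $\beta\le\gamma\le\alpha$.
\item Suppose $\CH$ holds, $\alpha=\omega_2$, and the iterands are forced to have size at most $\mathfrak c$. Then $\PP_\alpha$ is $\aleph_2$-cc and forces $\mathfrak c\le\aleph_2$, and any $\aleph_1$ reals of $V[G]$ lie in some $V[G_\xi]$, $\xi<\omega_2$.
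\end{enumerate}
\end{fact}

\subsection{Universality}

For $y\subseteq\omega$, let $y^1=y$ and $y^0=\omega\setminus y$.

\begin{definition}
For $z,y\subseteq\omega$ and $f\in\omega^\omega$, write $f\mathrel{R_z}y$ if for both $b<2$ there are infinitely many $k$ with $z\cap[k,f(k)]\subseteq y^b$. If $z\in N$ and $f\mathrel{R_z}y$ for all $f\in N$, we say that $y$ \emph{block-splits $z$ over $N$}.
\end{definition}

In this case $y$ block-splits every subset of $z$ in $N$, and $y$ splits $z$ if $z$ is infinite. A Cohen real over $N$ block-splits $\omega$. The relation $R_z$ is $G_\delta$, and by \cite[Section 3.2]{Schilhan} all $G_\delta$ relations have the total universality property. For $R_z$ this says the following.

\begin{fact}[Schilhan]\label{fact:univ}
Suppose $y$ block-splits $z$ over a countable model $N$, and let $\PP\in N$ be a forcing. Then there is a $\PP$-generic $J$ over $N$ such that $y$ block-splits $z$ over $N[J]$.
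\end{fact}

\begin{proof}
Let $p\in\PP$, a name $\dot f\in N$, $b<2$ and $n\in\omega$ be given. In $N$, take a decreasing sequence below $p$ deciding all values of $\dot f$, and let $f$ be the resulting function. There is $k\ge n$ with $z\cap[k,f(k)]\subseteq y^b$, and some term of the sequence forces $\dot f(k)=f(k)$. Build $J$ by interleaving these countably many tasks with the dense sets of $N$.
\end{proof}

\section{The forcing}

Fix a map $\pi\colon\omega\setminus\{0\}\to\omega\times\omega$ that takes each value infinitely often, and such that $\pi(t)=(j,i)$ implies $j<t$. Our forcing adds a strictly increasing $x\in\omega^\omega$, and we put
\[a_{j,i}=\{x(t):\pi(t)=(j,i)\}.\]

\subsection{Conditions}

\begin{definition}
A \emph{frame} $(F,L)$ consists of nonempty finite sets $F_n$, $n\in\omega$, together with sets $L_m(w)$ as follows. A \emph{word} is some $w\in\prod_{i<n}F_i$, where $n=|w|\ge1$. We call $w(i)$ the letter at \emph{position} $i$ and $w(0)$ the \emph{root letter}. For each word $w$ and $m<|w|$ we are given a nonempty set $L_m(w)\subseteq F_{|w|}$, such that:
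\begin{enumerate}
\item[(F1)] $L_m(w)$ increases with $m$;
\item[(F2)] $L_m(w)$ does not depend on the letters of $w$ at positions $\le m$;
\item[(F3)] $\wid(m):=\sup_w|L_m(w)|$ is finite for each $m$.
\end{enumerate}
\end{definition}

\begin{definition}
A \emph{schedule} $\sigma$ on a frame and its \emph{plays} are defined by simultaneous recursion. The empty sequence is a play, and $\sigma(\emptyset)$ is a word of length $1$. A \emph{move} after a play $s$ is any word $w\supseteq\sigma(s)$, and then $s\conc w$ is a play.

Let $s=\langle w_0,\dots,w_t\rangle$ be a play, and put $p_i=|w_i|$ and $p_{-1}=0$. The positions $0,p_0,\dots,p_t$ are called \emph{open}. We require that $\sigma(s)$ is a word of length $p_t+1$ such that
\begin{itemize}
\item $\sigma(s)(p_i)\in L_{p_{i-1}}(w_i)$ for $0\le i\le t$, and
\item $\sigma(s)$ agrees with $w_t$ at all positions that are not open.
\end{itemize}
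We write $\ell(s)=p_t$ and $\ell(\emptyset)=0$. Plays are finite unless we say otherwise.
\end{definition}

Thus a letter that a move jumps over is frozen for the rest of the play, while the schedule may keep changing the letters at open positions.

\begin{definition}
Consider $T=(r,F,L,\sigma,g)$, where the \emph{stem} $r\in\omega^{<\omega}$ is strictly increasing and $\sigma$ is a schedule on the frame $(F,L)$. The function $g$ gives each word a \emph{label} in $\omega$, larger than all entries of $r$, such that $|w|<|w'|$ implies $g(w)<g(w')$. For a play $s$ put
\[\tm(s)=|r|+|s|,\qquad K(s)=\{\sigma(s')\res(\ell(s)+1):s'\supseteq s\},\qquad \slk(s)=\frac{\tm(s)+1}{|K(s)|}.\]
We call $\slk(s)$ the \emph{slack} at $s$. For a move $w$ after $s$, let $\Ex(s,w)$ be the set of $i<g(w)$ for which there is a play $s'\supseteq s\conc w$ with
\[\pi(\tm(s'))=(\tm(s),i)\quad\text{and}\quad\sigma(s')\not\supseteq w.\]
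We say that $T$ is a \emph{condition} if:
\begin{enumerate}
\item[(C1)] the slack is always at least $1$, and it tends to infinity along every infinite play;
\item[(C2)] $\ex(s):=\sup_w|\Ex(s,w)|$ is finite for every play $s$.
\end{enumerate}
\end{definition}

The label of the move after $s$ is meant to become $x(\tm(s))$. So (C2) says that for all but boundedly many $i<x(j)$, the elements of $a_{j,i}$ are labels of extensions of the move that produced $x(j)$. Taking all $F_n$ to be singletons gives a condition.

The \emph{cone} $T_s$ at a play $s$ is the following condition. Its stem is $r$ followed by the labels of the moves of $s$. Its words are the words of $T$ of length $>\ell(s)$, with the first $\ell(s)+1$ letters merged into a single root letter. Its sets $L_m$ are the sets $L_{\ell(s)+m}$ of $T$, its labels are inherited, and its schedule is $s'\mapsto\sigma(s\conc s')$. By (C1), for every $n$ each condition has a cone whose slack is everywhere at least $n$.

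\subsection{The order}

\begin{definition}
An \emph{embedding} of a frame $(F',L')$ into $(F,L)$ consists of the following.
\begin{enumerate}
\item Integers $0=k_0<k_1<\dots$ and maps $e_n\colon F'_n\to\prod_{k_n\le i<k_{n+1}}F_i$. For a word $w$ of $F'$, let $e(w)$ be the concatenation of the strings $e_i(w(i))$.
\item For each word $w$ of $F'$, a word $\varphi(w)=e(w)\conc\rho_w$ of $F$ of length less than $k_{|w|+1}$. Put $\lambda(0)=0$ and $\lambda(m)=\max\{|\varphi(w)|:|w|=m\}$ for $m\ge1$.
\item For each $w$, say of length $n$, a string $\eta_w$ and a map $\psi_w\colon L_{\lambda(n-1)}(\varphi(w))\to F'_n$ such that
\[e_n(\psi_w(f))=\rho_w\conc f\conc\eta_w\quad\text{and}\quad\psi_w[L_{\lambda(m)}(\varphi(w))]\subseteq L'_m(w)\ \text{ for }m<n.\]
\end{enumerate}
We apply $\varphi$ to sequences of words termwise, writing $\varphi s$.
\end{definition}

Embeddings compose. Indeed, the function $\lambda$ of a composite $\varphi\circ\varphi'$ is at most $\lambda\circ\lambda'$, so by (F1) the maps $\psi'_w\circ\psi_{\varphi'(w)}$ restrict to maps as in (3).

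\begin{definition}
Let $S,T$ be conditions and $n\in\omega\cup\{\infty\}$. Write $S\le_nT$ if the stems are equal and there is an embedding of the frame of $S$ into that of $T$ such that, for every play $s$ of $S$,
\begin{itemize}
\item $\varphi s$ is a play of $T$ with the same labels, and
\item $\slk^S(s)\ge\min(n,\slk^T(\varphi s))$.
\end{itemize}
Write $S\le T$ if $S\le_0T_s$ for some play $s$. Let $\Q$ be the set of conditions with this order and a formal largest element.
\end{definition}

Whenever we write $S\le_nT$ we have a witnessing embedding in mind, and along chains we use composites. Each $\le_n$ is transitive. If $S\le_nT$, then $S_s\le_nT_{\varphi s}$, as is seen by merging the first $\ell(s)+1$ of the maps $e_i$. Hence $\le$ is transitive.

Conditions are coded by reals. Being a condition is $\Pi^1_1$, and the relations $\le_n$ and $\le$ between conditions are $\Sigma^1_1$. So all of these are absolute for models.

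Let $\dot x$ name the union of the stems in the generic filter $G$. For each $t$, the cones at plays of length $t$ are predense below $T$. Only finitely many plays have a given sequence of labels. So by K\"onig's lemma, if $T\in G$, then $T$ has an infinite play all of whose cones lie in $G$, and $x$ is $r$ followed by the labels of this play.

We record one observation. Suppose that an embedding of $S$ into $T$ maps plays to plays, preserves their labels, and is the identity on positions $<l$ and on words of length $\le l$. Since $\sigma^S(s)$ is itself a move after $s$, the words $\sigma^S(s)$ and $\sigma^T(\varphi s)$ agree at all positions $<l$. Therefore
\begin{equation}\label{eq:id}
K^S(s)\subseteq K^T(s)\ \text{ if }\ell(s)<l,\qquad\Ex^S(s,w)\subseteq\Ex^T(s,w)\ \text{ if }|w|\le l.
\end{equation}

\subsection{Constructing extensions}

The first lemma pulls a schedule back along an embedding. The set $B$ will be a singleton except in Section~\ref{sec:step}, and then we identify $F_0\times B$ with $F_0$.

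\begin{lemma}\label{lem:pull}
Let $(F',L')$ be embedded into the frame of a condition $T$. Suppose that $F'_0=F_0\times B$ and $e_0(f,b)=f\conc\eta$ for a fixed string $\eta$. Put $g'=g\circ\varphi$ and define $\sigma'$ recursively as follows. Given a play $s=\langle w_i:i<t\rangle$, choose any $b(s)\in B$. Let $\sigma'(s)$ have
\begin{itemize}
\item the root letter $(\sigma(\varphi s)(0),b(s))$,
\item the letter $\psi_{w_i}\big(\sigma(\varphi s)(|\varphi(w_i)|)\big)$ at position $|w_i|$, for $i<t$,
\item the letters of $w_{t-1}$ elsewhere.
\end{itemize}
Then:
\begin{enumerate}
\item $\sigma'$ is a schedule, and $\varphi$ maps plays to plays.
\item $|K'(s)|\le|B|\cdot|K(\varphi s)|$.
\item If $s'\supseteq s\conc w$, $\sigma(\varphi s')\supseteq\varphi(w)$ and $b(s')=b(s)$, then $\sigma'(s')\supseteq w$.
\end{enumerate}
In particular, if $|B|=1$, then $T'=(r,F',L',\sigma',g')$ is a condition, $T'\le_\infty T$, and $\Ex'(s,w)\subseteq\Ex(\varphi s,\varphi(w))$.
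\end{lemma}

\begin{proof}
Suppose inductively that $\varphi s$ is a play. Put $n_i=|w_i|$, $p_i=|\varphi(w_i)|$ and $n_{-1}=p_{-1}=0$. As $p_{i-1}\le\lambda(n_{i-1})$, the letter $\sigma(\varphi s)(p_i)$ lies in $L_{\lambda(n_{i-1})}(\varphi(w_i))$. So its image under $\psi_{w_i}$ is defined and lies in $L'_{n_{i-1}}(w_i)$, as required of a schedule.

Next, $e(\sigma'(s))\supseteq\sigma(\varphi s)$. To see this, recall that $\sigma(\varphi s)$ differs from $\varphi(w_{t-1})$ only at the positions $0$ and $p_i$. For $i<t-1$, the letter $w_{t-1}(n_i)$ is a value of $\psi_{w_i}$. Passing to another value of $\psi_{w_i}$ changes the image under $e$ only at position $p_i$. In the same way, changing the root letter affects only position $0$. Finally, the image of the last letter of $\sigma'(s)$ begins with $\rho_{w_{t-1}}\conc\sigma(\varphi s)(p_{t-1})$. Hence every move after $s$ is mapped to a move after $\varphi s$, proving (1).

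For $s'\supseteq s$, the word $\sigma'(s')\res(\ell(s)+1)$ is determined by $s$, $b(s')$ and the letters of $\sigma(\varphi s')$ at the open positions of $\varphi s$. This gives (2). Under the hypotheses of (3), those letters are the ones of $\sigma(\varphi s)$. So $\sigma'(s')$ agrees with $\sigma'(s)\subseteq w$ at the open positions of $s$. At all other positions below $|w|$, it agrees with $w$ because those letters are frozen.
\end{proof}

We obtain embeddings from the following \emph{basic construction}. Start with $F'_0$ and $e_0$ as in Lemma~\ref{lem:pull}. At the beginning of round $n\ge1$ we know $F'_i$ and $e_i$ for $i<n$, as well as $\varphi$ on words of length $<n$. The round has three steps.
\begin{enumerate}
\item[(a)] We may append one common string to all values of $e_{n-1}$, raising $k_n$.
\item[(b)] For each word $w$ of length $n$ we choose an arbitrary $\varphi(w)=e(w)\conc\rho_w$.
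\item[(c)] We take $k_{n+1}$ larger than all these $|\varphi(w)|$. We choose strings $\eta_w$ so that the strings $\psi_w(f):=\rho_w\conc f\conc\eta_w$, for $f\in L_{\lambda(n-1)}(\varphi(w))$, fill the positions $[k_n,k_{n+1})$. Let $F'_n$ be the set of all these strings and $e_n$ the inclusion.
\end{enumerate}
Let $L'_m(w)$ be the union of the sets $\psi_{w'}[L_{\lambda(m)}(\varphi(w'))]$, over all $w'$ of length $|w|$ that agree with $w$ at positions $>m$. Then (F1) and (F2) hold, and
\begin{equation}\label{eq:size}
|L'_m(w)|\le\wid(\lambda(m))\prod_{i\le m}|F'_i|,\qquad|F'_n|\le\wid(\lambda(n-1))\prod_{i<n}|F'_i|.
\end{equation}
So we get a frame and an embedding. Note that the bound on $|F'_n|$ is known before round $n$ starts.

The next lemma all ows us to strengthen one cone while keeping the rest of the condition. This is what the sets $L_m(w)$ are for.

\begin{lemma}[Lifting]\label{lem:lift}
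Let $s=s^-\conc w^*$ be a play of $T$, let $l=\ell(s)$, and let $S\le_nT_s$. Then there is $T^*\le_nT$ with the following properties.
\begin{enumerate}
\item The embedding $\varphi$ is the identity on positions $<l$ and on words of length $\le l$. Moreover $T^*_s\le_\infty S$, and on plays the composite $T^*_s\to S\to T_s$ agrees with $\varphi$.
\item If a play $s'$ does not extend $s$, then $\slk^*(s')\ge\slk(\varphi s')$ and $\ex^*(s')\le\ex(\varphi s')$.
\item Let $m<l$. Then $|L^*_m(w)|\le|L_m(\varphi(w))|$, except when $|w|=l$, $\ell(s^-)\le m$, and $w$ agrees with $w^*$ at positions $>m$. In that case $|L^*_m(w)|\le(|r|+m+2)\,|L_m(w)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e^S,\varphi^S,\psi^S$ be the embedding of $S$ into $T_s$, where we view words of $T_s$ as words of $T$. Let $C=K^S(\emptyset)$, viewed as a set of root letters of $S$, and fix $c_0\in C$. By (C1),
\[|C|\le\tm(s)+1\le|r|+\ell(s^-)+2.\]
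For $c\in C$ write $e^S_0(c)=\tau_c\conc\zeta_c$ with $|\tau_c|=l+1$. If $c$ is the root letter of $\sigma^S(s')$, then $\varphi^S(\sigma^S(s'))$ is a move after $s\conc\varphi^Ss'$, and so
\begin{equation}\label{eq:tau}
\tau_c=\sigma(s\conc\varphi^Ss')\res(l+1).
\end{equation}

Let $F^*_i=F_i$ for $i<l$, let $F^*_l=F_l\times C$, and let $F^*_{l+i}=F^S_i$ for $i\ge1$. A word of length $>l$ can be written as $[\tau,v]$, where $\tau$ is a word of $T$ of length $l+1$ and $v$ is a word of $S$ with root letter in $C$.

Below $l$ the embedding is the identity. Put $e_l(f,c)=f\conc\zeta_c$ and $e_{l+i}=e^S_i$. For $|w|=l$, let $\varphi(w)=w$ and $\psi_w(f)=(f,c_0)$. Let $\varphi[\tau,v]$ be $\varphi^S(v)$ with its first $l+1$ letters replaced by $\tau$. By (F2),
\[L_m(\varphi[\tau,v])=L_m(\varphi^S(v))\quad\text{for }m\ge l.\]
So we can let $\psi_{[\tau,v]}$ be a restriction of $\psi^S_v$. Now define $L^*$.
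\begin{itemize}
\item If $|w|<l$, then $L^*_m(w)=L_m(w)$.
\item If $|w|=l$, then $L^*_m(w)$ is $L_m(w)\times C$ in the exceptional case of (3), and $L_m(w)\times\{c_0\}$ otherwise.
\item $L^*_m[\tau,v]$ is $\psi^S_v[L_m(\varphi[\tau,v])]$ for $m<l$, and $L^S_{m-l}(v)$ for $m\ge l$.
\end{itemize}
The displayed equality shows that $L^*_{l-1}[\tau,v]\subseteq L^S_0(v)$, which gives (F1). Properties (F2) and (F3) are inherited from $T$ and $S$, and (3) holds. Thus we have a frame embedded into that of $T$. Put $g^*=g\circ\varphi$.

On plays that do not extend $s$, define $\sigma^*$ as in Lemma~\ref{lem:pull}. On plays extending $s$ we copy $S$. Namely, write $\hat v=[\tau_{v(0)},v]$ and put
\[\sigma^*(s\conc\langle\hat v_0,\dots,\hat v_{t-1}\rangle)=\widehat{\sigma^S(\langle v_0,\dots,v_{t-1}\rangle)}.\]
By \eqref{eq:tau} and the definition of $L^*_{\ell(s^-)}(w^*)$, this satisfies the requirements on a schedule at positions $\le l$. At later positions it does so because $\sigma^S$ does. Since $\varphi(\hat v)=\varphi^S(v)$, plays are mapped to plays. The map $[\tau,v]\mapsto v$ witnesses (1), and on plays extending $s$ the functions $\slk$ and $\ex$ are those of $S$.

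Finally, (2) follows from Lemma~\ref{lem:pull} for plays and moves that leave $s$, and from \eqref{eq:id} for those along $s$. In particular $T^*$ satisfies (C1) and (C2), and $T^*\le_nT$.
\end{proof}

\subsection{Fusion}

A \emph{fusion} below $T$ proceeds as follows. At stage $0$ we choose $n(\emptyset)\le\infty$ and pass to a $\le_{n(\emptyset)}$-extension of $T$. At stage $l\ge1$ we go through the finitely many plays $s$ with $\ell(s)=l$. For each of them we choose $n(s)\le\infty$ and a $\le_{n(s)}$-extension of the current cone at $s$, and we lift it by Lemma~\ref{lem:lift}. If we do nothing at $s$, we put $n(s)=\infty$.

Let $T^l$ be the outcome of stage $l$. Later stages do not change the alphabets at positions $\le l$, the labels of words of length $\le l+1$, the sets $L_m(w)$ for $|w|\le l$, or the schedule on plays with $\ell(s)\le l$. So there is a limit structure $T^\infty$. The composite embeddings into any intermediate condition stabilize in the same way.

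\begin{lemma}\label{lem:fusion}
If $n(s)\to\infty$ along every infinite play of $T^\infty$, then $T^\infty$ is a condition. If $n(s)\ge n$ for all $s$, it is a $\le_n$-extension of $T$ and of every intermediate condition.
\end{lemma}

\begin{proof}
For (F3), fix $m$ and a word $w$ of length $l>m$. By Lemma~\ref{lem:lift}(3), at the beginning of stage $l$ we have $|L_m(w)|\le\wid^{T^m}(m)$. During stage $l$, this size is multiplied by at most $|r|+m+2$ for each play $s^-\conc w^*$ such that $\ell(s^-)\le m$ and $w^*$ agrees with $w$ above $m$. Such a play is determined by $s^-$ and $w^*\res(m+1)$. So the number of these plays has a bound that does not depend on $w$.

For (C2), Lemma~\ref{lem:lift}(2) shows that $\ex(s)$ does not increase after stage $\ell(s)$. By \eqref{eq:id}, the same bound holds in $T^\infty$.

By \eqref{eq:id} again, the slack at $s$ in $T^\infty$ is at least the slack at $s$ in $T^l$, for any $l\ge\ell(s)$. In particular it is at least $1$, and the last assertion of the lemma follows once (C1) is known. So let $\bar w$ be an infinite play and $n\in\omega$. Choose $t_0$ with $n(\bar w\res t)\ge n$ for all $t\ge t_0$, and let $l=\ell(\bar w\res t_0)$. After stage $l$, the slack along the image of $\bar w$ can only be lowered by lifts at longer initial segments of $\bar w$. Hence
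\[\slk^{T^\infty}(\bar w\res t)\ge\min\big(n,\slk^{T^l}(\varphi(\bar w\res t))\big)\]
for all $t$. The right side equals $n$ for large $t$.
\end{proof}

A set $X$ of words is \emph{dense above} $\rho$ if every word extending $\rho$ has an extension in $X$. If such a set is partitioned into finitely many pieces, then one piece is dense above some extension of $\rho$.

\begin{lemma}\label{lem:canon}
For each play $s$ of $T$, let $\mathcal A_s$ be a finite set of functions from the moves after $s$ to $\omega$. Then there is $S\le_\infty T$ such that, for every play $s$ of $S$ and every $\alpha\in\mathcal A_{\varphi s}$, the function $\alpha\circ\varphi$ is constant or finite-to-one on the moves after $s$.
\end{lemma}

\begin{proof}
Both alternatives persist under $\le_0$. So by fusion it suffices to treat one function $\alpha$ and $s=\emptyset$. We use the basic construction and Lemma~\ref{lem:pull}.

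Suppose some fibre of $\alpha$ is dense above a word $\sigma(\emptyset)\conc\eta$. Then let $e_0(f)=f\conc\eta$, and choose $\varphi(w)$ in this fibre whenever $w\supseteq\sigma(\emptyset)$. Otherwise let $e_0$ be the identity. For each $w\supseteq\sigma(\emptyset)$ we can then choose $\varphi(w)$ with $\alpha(\varphi(w))>|w|$.
\end{proof}

\subsection{Properness and the Laver property}

Call an open set $D\subseteq\Q$ \emph{inductive} if $T\in D$ whenever $T_{\langle w\rangle}\in D$ for all first moves $w$ of $T$. For example, the conditions forcing a given sentence form an inductive set. For open $D$, so does the set $D^*$ of conditions $T$ in which every infinite play has an initial segment $s$ with $T_s\in D$.

\begin{lemma}[Pure decision]\label{lem:pure}
Let $D$ be a finite union of inductive sets $D_i$, and suppose that $D$ is dense below $T$. Then for each $n\in\omega$ there is $S\le_nT$ in $D$.
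\end{lemma}

\begin{proof}
Suppose not. Perform a fusion in which, whenever the current cone at $s$ is not in $D$ but has a $\le_n$-extension in $D$, we use such an extension. This happens at most once along each infinite play, so the limit is a condition $T'\le_nT$. By construction,
\begin{equation}\label{eq:acc}
\text{if $T'_s$ has a $\le_n$-extension in $D$, then $T'_s\in D$.}
\end{equation}
Colour a play $s$ of $T'$ by the least $i$ with $T'_s\in D_i$, and by $*$ if there is none. By Lemma~\ref{lem:canon}, there is $T''\le_\infty T'$ such that, for each play $s$ of $T''$, the colour of $\varphi(s\conc w)$ does not depend on $w$. If this colour is $i\ne*$, then $T''_s\in D_i$ by inductiveness, and so $\varphi s$ does not have colour $*$ by \eqref{eq:acc}. The empty play has colour $*$. Hence $\varphi s$ has colour $*$ for every play $s$ of $T''$.

Now take an extension of $T''$ in $D$, and pass to a cone of it whose slack is everywhere at least $n$. This is a $\le_n$-extension of some $T'_{\varphi s}$, contradicting \eqref{eq:acc}.
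\end{proof}

In particular, a name with finitely many possible values can be decided by a $\le_n$-extension.

\begin{thm}\label{thm:master}
Let $N$ be a countable model and $T\in\Q^N$. There are $T^*\le_2T$ and conditions $T^{(s)}\in\Q^N$, indexed by the plays of $T^*$, such that:
\begin{enumerate}
\item $T^*_s\le_0T^{(s)}\le_0T_{\varphi s}$.
\item For every infinite play $\bar w$ of $T^*$, in $V$ or in a forcing extension, the conditions $T^{(\bar w\res t)}$ are decreasing and generate a $\Q^N$-generic filter $H_{\bar w}$ over $N$.
\end{enumerate}
These objects can be found in any forcing extension of $N$ in which $\mathcal P(\Q)^N$ is countable. In particular, $T^*$ forces that some $N$-generic filter $H\ni T$ is contained in $G$, and $\Q$ is proper.
\end{thm}

\begin{proof}
Enumerate the dense open subsets of $\Q^N$ in $N$ as $D_n$, and compute $D_n^*$ in $N$. Perform a fusion which, at each play of length $n$, uses a $\le_{n+2}$-extension in $D_n^*$. Such an extension is given by Lemma~\ref{lem:pure} in $N$. All intermediate conditions lie in $N$, and only the enumeration is needed from outside. Let $T^*$ be the limit, and let $T^{(s)}$ be the cone at $s$ at the end of stage $\ell(s)$. Then (1) holds, and the $T^{(s)}$ decrease along plays.

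Given $\bar w$ and $n$, let $S=T^{(\bar w\res n)}\in D_n^*$. The tree of plays $s$ of $S$ with $S_s\notin D_n$ is well-founded in $N$, and therefore in every larger model. So the image in $S$ of the rest of $\bar w$ leaves this tree. It follows that $T^{(\bar w\res t)}\in D_n$ for some $t$.

If $T^*\in G$, take $\bar w$ whose cones all lie in $G$. Then $H_{\bar w}\subseteq G$.
\end{proof}

\begin{thm}\label{thm:laver}
$\Q$ has the Laver property.
\end{thm}

\begin{proof}
Let $T$ force that $\dot f$ is bounded by a given ground model function. By Lemma~\ref{lem:pure} and a fusion with $n(s)=|s|$, we may assume that each $T_{s\conc w}$ decides $\dot f\res g(w)$. Denote the value by $f_{s\conc w}$.

We build $T'\le_\infty T$ by the basic construction, with $F'_0=F_0$ and the schedule of Lemma~\ref{lem:pull}. Along the way we choose integers $0=m_0<m_1<\dots$ and decreasing sets $X_n$ of words of $T$. After step (a) of round $n$, the set $X_n$ will be dense above $e(\tau)$ for every new word $\tau$ of length $n$. Initially $X_0$ contains all words.

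An \emph{$n$-state} is a pair $(s,\tau)$, where $s$ is a play of $T'$ with $\ell(s)<n$ and $\tau\supseteq\sigma'(s)$ is a word of length $n$. There is just one $1$-state. By \eqref{eq:size}, at the beginning of round $n$ we can choose $m_n$ at least as large as the number of $(n+1)$-states.

For each $\tau$ of length $n$, colour the words $w\in X_{n-1}$ that extend $e(\tau)$ and satisfy $g(w)\ge m_n$ by the tuple
\[\big\langle f_{\varphi s\conc w}\res m_n:(s,\tau)\text{ is an $n$-state}\big\rangle.\]
There are finitely many colours. Treating the $\tau$ one after another, we find a single string $\eta$ such that, for each $\tau$, one colour class is dense above $e(\tau)\conc\eta$. Append $\eta$ in step (a), and let $X_n$ be the union of these classes. In step (b), choose all $\varphi(w)$ in $X_n$.

Consider an infinite play of $T'$. Let $s$ consist of its moves of length $<n$, and let $w$ be the next move. Then $(s,w\res n)$ is an $n$-state and $\varphi(w)\in X_n$. So the value of $\dot f\res m_n$ forced by $T'_{s\conc w}$ depends only on this state. Consequently, for $m_{n-1}\le i<m_n$, the condition $T'$ leaves at most $\max(1,m_{n-1})\le2^i$ possibilities for $\dot f(i)$.
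\end{proof}

\subsection{Destroying $\omega$-splitting families}

\begin{thm}\label{thm:reap}
$\Q$ forces that no ground model set splits all of the $a_{j,i}$.
\end{thm}

\begin{proof}
Let $T$ and $y\subseteq\omega$ be given. By Lemma~\ref{lem:canon}, we may assume that for some $b<2$ all words extending $\sigma(\emptyset)$ have their labels in $y^b$. Choose a first move $w$ with $g(w)>\ex(\emptyset)$, and then some $i<g(w)$ outside $\Ex(\emptyset,w)$. Let $j=|r|$. After any play $s\supseteq\langle w\rangle$ with $\pi(\tm(s))=(j,i)$, every move extends $w$. So $T_{\langle w\rangle}$ forces $a_{j,i}\subseteq y^b$.
\end{proof}

\section{Preservation theorems}

We cannot keep a real $\omega$-splitting, so we will keep it block-splitting on a shrinking family of sets.

\subsection{Thin sets}

\begin{definition}
Let $x\in\omega^\omega$ be strictly increasing and $u\subseteq\omega$. Put
\[E_j(u,x)=\{i<x(j):\exists t\,(\pi(t)=(j,i)\wedge u\cap[x(t-1),x(t+1))\ne\emptyset)\}.\]
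For $h\in\omega^\omega$, we say that $u$ is \emph{$h$-thin for $x$} if $|u\cap x(j)|\le h(j)$ and $|E_j(u,x)|\le h(j)$ for all $j$.
\end{definition}

\begin{lemma}\label{lem:thin}
Let $x_n$, $n\in\omega$, be strictly increasing, and put $h_n(j)=2n+j+2$. Then every infinite $z$ has an infinite subset that is $h_n$-thin for $x_n$, for all $n$.
\end{lemma}

\begin{proof}
First fix one $x$. A number $k\in[x(t),x(t+1))$, where $t\ge1$, contributes to the sets $E_j$ only through the pairs $\pi(t)$ and $\pi(t+1)$. Consider either of these two maps $k\mapsto(j,i)$. Every infinite set has an infinite subset on which this map is constant, or $j$ is injective, or always $i\ge x(j)$. Hence every infinite set has an infinite subset $z'$ with $|E_j(z',x)|\le2$ for all $j$.

Choose infinite sets $z\supseteq z_0\supseteq z_1\supseteq\dots$ such that $z_n$ has this property for $x_n$. Let $u=\{k_0<k_1<\dots\}$, where $k_n\in z_n$ and $k_n\ge x_m(n)$ for all $m\le n$. Then $|E_j(u,x_n)|\le2n+2$ and $|u\cap x_n(j)|\le\max(n,j)$.
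\end{proof}

Fix a pairing function $\langle n,j\rangle$.

\begin{lemma}\label{lem:capture}
Let $\PP$ have the Laver property, and let $z$ and $\langle x_n,h_n:n\in\omega\rangle$ be in the ground model. Suppose $p$ forces that $\dot u\subseteq z$ and that $\dot u$ is $h_n$-thin for $x_n$, for all $n$. Put $h_n^+(j)=2^{\langle n,j\rangle}h_n(j)$. Then there are $q\le p$ and $v\subseteq z$ such that $q\Vdash\dot u\subseteq v$ and $v$ is $h^+_n$-thin for $x_n$, for all $n$.
\end{lemma}

\begin{proof}
Apply the Laver property to the function
\[\langle n,j\rangle\mapsto(\dot u\cap x_n(j),E_j(\dot u,x_n)),\]
whose values are pairs of subsets of $x_n(j)$ of size at most $h_n(j)$. Taking unions, we get $q\le p$ and sets $A_{n,j}$, $B_{n,j}$ of size at most $h_n^+(j)$ such that $q$ forces $\dot u\cap x_n(j)\subseteq A_{n,j}$ and $E_j(\dot u,x_n)\subseteq B_{n,j}$. Let $v$ consist of the $k\in z$ with $\{k\}\cap x_n(j)\subseteq A_{n,j}$ and $E_j(\{k\},x_n)\subseteq B_{n,j}$ for all $n$ and $j$. This works, because $E_j(v,x_n)=\bigcup_{k\in v}E_j(\{k\},x_n)$.
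\end{proof}

\subsection{A single step}\label{sec:step}

\begin{thm}\label{thm:step}
Let $N$ be a countable model and $T,z,h,\dot u\in N$. Suppose that, in $N$, the condition $T$ forces that $\dot u\subseteq z$ and that $\dot u$ is $h$-thin for $\dot x$. Let $y$ block-split $z$ over $N$. Then some $T'\le T$ forces that there is an $N$-generic filter $H\subseteq G$ with $T\in H$ such that $y$ block-splits $\dot u^H$ over $N[H]$.
\end{thm}

\begin{proof}
\emph{Step 1: reading $\dot u$.} Work in $N$. Passing to a cone, we may assume that the stem $r$ is nonempty and the slack is everywhere at least $2$. Use Lemma~\ref{lem:pure} and a fusion with $n(s)=|s|+2$. We may then assume that for each play $s\conc w$, with $t=\tm(s)$, the cone $T_{s\conc w}$ decides
\[\dot u\cap\dot x(t)=A(s\conc w)\quad\text{and}\quad E_t(\dot u,\dot x)=E(s\conc w).\]
Both sets have size at most $h(t)$.

Now apply Lemma~\ref{lem:canon}. We may assume that for each $s$ and $i<h(\tm(s))$, the $i$-th element of $A(s\conc w)$ is a constant or a finite-to-one function of $w$. Here ``undefined'' counts as a value. Let $U(s)$ be the set of those numbers that occur as constant values. If $s$ is nonempty, then $A(s)$ is an initial segment of every $A(s\conc w)$. So
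\begin{equation}\label{eq:AU}
A(s)\subseteq U(s)\subseteq A(s\conc w)\subseteq U(s\conc w)\subseteq z,
\end{equation}
where the first inclusion is omitted for $s=\emptyset$.

Put $\Delta(s,w)=U(s\conc w)\setminus U(s)$. Each element of this finite set is either a value at $w$ of one of the finite-to-one functions, or at least $g(w)$. Thus, for fixed $s$ and with $\min\emptyset=\infty$,
\begin{equation}\label{eq:inf}
\min\Delta(s,w)\to\infty\quad\text{as }|w|\to\infty.
\end{equation}
We transfer $A$, $E$, $U$ and $\Delta$ to $\le_0$-extensions of $T$ along the embeddings, keeping the same notation. Properties \eqref{eq:AU} and \eqref{eq:inf} persist.

\emph{Step 2: universality.} By Fact~\ref{fact:univ}, there is a forcing extension $N[J]$ in which $\mathcal P(\Q)^N$ is countable and over which $y$ still block-splits $z$. In $N[J]$, take $T^*\le_2T$ and the conditions $T^{(s)}$ from Theorem~\ref{thm:master}. The slack of $T^*$ is everywhere at least $2$.

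\emph{Step 3: doubling the frame.} Apply the basic construction to $T^*$, with $F'_0=F^*_0\times2$ and $e_0(f,b)=f$. Suppose that in round $n$ we have to choose $\varphi(w)$, where $w$ has root letter $(f,b)$. For a word $v$ of $T^*$, let $\Delta_n(v)\subseteq z$ be the union of the sets $\Delta(s,v)$, over the finitely many plays $s$ of $T^*$ such that $\ell(s)\le\lambda(n-1)$ and $v$ is a move after $s$.

By \eqref{eq:inf}, the model $N[J]$ contains words $v_k\supseteq e(w)$, $k\in\omega$, and a function $d$ such that $\Delta_n(v_k)\subseteq[k,d(k)]$ for all $k$. As $y$ block-splits $z$ over $N[J]$, there is $k$ with $\Delta_n(v_k)\subseteq y^b$. Put $\varphi(w)=v_k$.

We will define the schedule of $T'$ by Lemma~\ref{lem:pull}. However the bits $b(s)$ are chosen, every play $s\conc w$ of $T'$ then satisfies
\begin{equation}\label{eq:colour}
\Delta(s,w)\subseteq y^{b(s)}.
\end{equation}

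\emph{Step 4: choosing the bits.} Let $(\dot f_n,b_n)$ list all pairs of a name in $N$ for an element of $\omega^\omega$ and a bit, each pair infinitely often. We divide every play of $T'$ into consecutive phases. Phase $0$ starts at the empty play. If phase $n$ starts at $s$, put $k=\max(U(s)\cup\{n\})+1$. Phase $n+1$ starts at the first proper extension $s^+$ of $s$ for which $T^{(\varphi s^+)}$ decides $\dot f_n(k)$ to be a number below the last label of $s^+$.

Let $s$ be a play with $\pi(\tm(s))=(j,i)$. Call $s$ \emph{bound} if it has an initial segment $s_0\conc w$ such that
\[\tm(s_0)=j,\qquad i<g'(w),\qquad i\notin E(s_0\conc w).\]
In this case put $b(s)=b(s_0)$. Otherwise put $b(s)=b_n$, where $n$ is the current phase.

By Lemma~\ref{lem:pull}(2), the slack is at worst halved, so (C1) holds. By Lemma~\ref{lem:pull}(3),
\[\Ex'(s,w)\subseteq\Ex^*(\varphi s,\varphi(w))\cup E(s\conc w).\]
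Since $|E(s\conc w)|\le h(\tm(s))$, we get (C2). Hence $T'$ is a condition and $T'\le_0T^*$.

\emph{Step 5: verification.} Let $T'\in G$, and take an infinite play $\bar w$ of $T'$ whose cones lie in $G$. Then $H=H_{\varphi\bar w}\subseteq G$ is generic over $N$, with generic real $x$. Put $u=\dot u^H$. By Theorem~\ref{thm:master}(1), the sets $A$ and $E$ along $\bar w$ give the true values of $u\cap x(t)$ and $E_t(u,x)$.

Suppose that $s\conc w$ is an initial segment of $\bar w$, that $s$ is bound, and that $t=\tm(s)$. By \eqref{eq:AU},
\[\Delta(s,w)\subseteq u\cap[x(t-1),x(t+1)).\]
The right side is empty, since $\pi(t)=(j,i)$ with $i<x(j)$ and $i\notin E_j(u,x)$. So only plays that are not bound contribute new elements to $U$.

Every phase ends, as $H$ is generic. Let phase $n$ run from $s$ to $s^+$, with $k$ as in Step 4. By the previous paragraph and \eqref{eq:colour},
\[u\cap[k,\dot f_n^H(k)]\subseteq A(s^+)\setminus U(s)\subseteq U(s^+)\setminus U(s)\subseteq y^{b_n}.\]
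Since $k>n$ and each pair is listed infinitely often, $y$ block-splits $u$ over $N[H]$.
\end{proof}

\subsection{Iterations}

Let $\PP_\alpha$ denote the countable support iteration of $\Q$ of length $\alpha$, with generic reals $\dot x_\xi$. Let $M$ be a countable model, and let $\bar\PP_{\bar\alpha}$ be the iteration of some length $\bar\alpha$ as defined in $M$. Fix a strictly increasing map $\iota\colon\bar\alpha\to\alpha$.

We say that a $\bar\PP_\gamma$-generic filter $H$ over $M$ \emph{follows} $G$ if $H(\xi)\subseteq G(\iota(\xi))$ for all $\xi<\gamma$. We say that a name $\dot u$ is \emph{forced to be thin on} an interval $I$ if there is $\langle h_\xi:\xi\in I\rangle\in M$ such that $\dot u$ is forced to be $h_\xi$-thin for $\dot x_\xi$, for all $\xi\in I$.

\begin{thm}\label{thm:iter}
Let $p\in\bar\PP_{\bar\alpha}$.
\begin{enumerate}
\item Some $q\in\PP_\alpha$ forces that there is a $\bar\PP_{\bar\alpha}$-generic filter $H\ni p$ over $M$ that follows $G$.
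\item Suppose that $\bar\alpha$ is countable in $M$, that $p$ forces $\dot u\in M$ to be thin on $[0,\bar\alpha)$, and that $y$ block-splits $\omega$ over $M$. Then we can also arrange that $y$ block-splits $\dot u^H$ over $M[H]$.
\end{enumerate}
\end{thm}

\begin{proof}
We prove (2). For (1), delete everything that concerns $y$, $z$ and $\dot u$, and use Theorem~\ref{thm:master} in place of Theorem~\ref{thm:step}.

Put $\gamma^*=\sup\{\iota(\xi)+1:\xi<\gamma\}$. The case $\beta=0$, $\gamma=\bar\alpha$, $z=\omega$ of the following claim is what we need.

\begin{claim}
Let $\beta\le\gamma\le\bar\alpha$. Suppose $q\in\PP_{\beta^*}$ forces the following about objects $H,p,z,\dot u$ given by $\PP_{\beta^*}$-names:
\begin{enumerate}
\item[(i)] $H$ is $\bar\PP_\beta$-generic over $M$ and follows $G$, and $p\in\bar\PP_\gamma/H$;
\item[(ii)] $y$ block-splits $z$ over $M[H]$;
\item[(iii)] over $M[H]$, the condition $p$ forces $\dot u$ to be a subset of $z$ and thin on $[\beta,\gamma)$.
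\end{enumerate}
Then there is $q'\in\PP_{\gamma^*}$ with $q'\res\beta^*=q$ which forces that $H$ extends to a $\bar\PP_\gamma$-generic $H'\ni p$ that follows $G$, such that $y$ block-splits $\dot u^{H'}$ over $M[H']$.
\end{claim}

We use induction on $\gamma$. The case $\beta=\gamma$ is trivial. First note the following consequence of Fact~\ref{fact:iter}(1) and Lemma~\ref{lem:capture}, applied to the forcing between $\delta$ and $\gamma$.

\smallskip
\noindent$(*)$ \emph{Under (i)--(iii), let $\beta\le\delta\le\gamma$. Then there are $p'\le p$ in $\bar\PP_\gamma/H$ and a $\bar\PP_\delta/H$-name $\dot v$ such that $p'$ forces $\dot u\subseteq\dot v$, and $p'\res\delta$ forces $\dot v$ to be a subset of $z$ and thin on $[\beta,\delta)$.}
\smallskip

\noindent The new bounds $h^+_\xi$ lie in $M$, because $\bar\alpha$ is countable there.

Let $\gamma=\delta+1>\beta$. Take $p'$ and $\dot v$ from $(*)$, and apply the inductive hypothesis to $p'\res\delta$ and $\dot v$. This yields a condition in $\PP_{\delta^*}$ and a name for a generic $H_\delta$. In $V[G_{\iota(\delta)}]$, apply Theorem~\ref{thm:step} to the countable model $M[H_\delta]$, the condition $p'(\delta)$, the set $\dot v^{H_\delta}$ and the name $\dot u$. Put a name for the resulting condition at coordinate $\iota(\delta)$.

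Now let $\gamma$ be a limit, and choose $\beta=\beta_0<\beta_1<\dots$ cofinal in $\gamma$. List the dense open subsets of $\bar\PP_\gamma$ in $M$ as $D_n$. List as $(\dot f_n,b_n)$ the pairs of a $\bar\PP_\gamma$-name in $M$ for an element of $\omega^\omega$ and a bit, each infinitely often. We construct conditions $q_n\in\PP_{\beta_n^*}$, each an initial segment of the next, and names for $H_n,p_n,z_n$. The condition $q_n$ will force that $H_n,p_n,z_n,\dot u$ satisfy (i)--(iii) for $\beta_n$. We start with the given objects.

At step $n$, first extend $p_n$ within $\bar\PP_\gamma/H_n$ to a member of $D_n$. As in the proof of Fact~\ref{fact:univ}, applied over $M[H_n]$, extend it further so that for some $k\ge n$ it decides $\dot f_n(k)$ and
\[z_n\cap[k,\dot f_n(k)]\subseteq y^{b_n}.\]
Then apply $(*)$ with $\delta=\beta_{n+1}$ to obtain $p_{n+1}$ and $\dot v$. The inductive hypothesis for $p_{n+1}\res\beta_{n+1}$ and $\dot v$ gives $q_{n+1}$ and $H_{n+1}$. Put $z_{n+1}=\dot v^{H_{n+1}}$.

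Let $q'=\bigcup_nq_n$. It forces that the $p_n$ are decreasing and generate a generic filter $H'$ over $M$. Since $p_m\res\beta_n\in H_n$ for all $m$, the restriction of $H'$ to $\bar\PP_{\beta_n}$ is $H_n$. So $H'$ follows $G$. Finally, $\dot u^{H'}\subseteq z_n$ for all $n$. The choices of $k$ therefore show that $y$ block-splits $\dot u^{H'}$ over $M[H']$.
\end{proof}

\section{The model}

A set can only be made thin for countably many generic reals at once. So we first move a given name to an iteration of countable length.

\begin{thm}\label{thm:splitting}
$\PP_{\omega_2}$ forces that every infinite subset of $\omega$ is split by a ground model set.
\end{thm}

\begin{proof}
Let $p$ force that $\dot z\subseteq\omega$ is infinite. Take a countable $M_0\prec H(\theta)$ containing $p$, $\dot z$ and the iteration. Denote its transitive collapse by $\bar M_0$ and the images of these objects by bars. Let $\iota\colon\bar\alpha\to\omega_2$ be the increasing enumeration of $C=M_0\cap\omega_2$.

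Apply Theorem~\ref{thm:iter}(1) to $\bar M_0$ and the identity map on $\bar\alpha$. We obtain $p_1\in\PP_{\bar\alpha}$ and a name $\dot H_0$ such that $p_1$ forces that $\dot H_0\ni\bar p$ is generic over $\bar M_0$ and follows the generic filter of $\PP_{\bar\alpha}$. Enumerate $\bar\alpha$ in order type $\omega$. By Lemma~\ref{lem:thin}, there is a $\PP_{\bar\alpha}$-name $\dot u$ for an infinite subset of $\bar z^{\dot H_0}$ that is forced to be thin for each $\dot x_\xi$, $\xi<\bar\alpha$, with bounds from the ground model.

Let $M$ be the collapse of a countable elementary submodel containing all of this, and let $y\in V$ be a Cohen real over $M$. Apply Theorem~\ref{thm:iter}(2) to $M$ and $\iota$, with the collapses of $p_1$ and $\dot u$. Let $q\in\PP_{\omega_2}$ be the resulting condition, and let $G\ni q$ be generic. In $V[G]$ we get an $M$-generic $H$ that follows $G$, and with it an $\bar M_0$-generic $H_0\in M[H]$ containing $\bar p$. They satisfy
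\[H_0(\xi)\subseteq H(\xi)\subseteq G(\iota(\xi))\quad\text{for all }\xi<\bar\alpha.\]
Moreover, $y$ splits $\dot u^H$, and therefore also $\bar z^{H_0}$.

We claim that every $p'\in\PP_{\omega_2}\cap M_0$ whose collapse lies in $H_0$ belongs to $G$. We show by induction on $\delta\in C\cup\{\omega_2\}$ that $p'\res\delta\in G_\delta$ for all such $p'$. Let $\iota(\xi)<\delta$. By the inductive hypothesis, any $\PP_{\iota(\xi)}$-name in $M_0$ for a real has the same value under $G$ as its collapse has under $H_0$. In particular, the value of $p'(\iota(\xi))$ lies in $H_0(\xi)\subseteq G(\iota(\xi))$. Outside $C$ the condition $p'$ is trivial. So $p'\res\delta\in G_\delta$.

It follows that $p\in G$ and $\dot z^G=\bar z^{H_0}$. Thus some extension of $p$ forces that $y$ splits $\dot z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $\CH$ and force with $\PP_{\omega_2}$. By Theorems~\ref{thm:master} and~\ref{thm:laver} and Fact~\ref{fact:iter}, the forcing is proper, preserves cardinals and forces $\mathfrak c\le\aleph_2$. By Theorem~\ref{thm:splitting}, $\mathcal P(\omega)\cap V$ is a splitting family in the extension, so $\mathfrak s=\aleph_1$. Any family of $\aleph_1$ subsets of $\omega$ lies in some $V[G_\xi]$. By Theorem~\ref{thm:reap}, none of its members splits all the sets $a_{j,i}$ derived from $x_\xi$. Hence $\mathfrak s_\omega=\mathfrak c=\aleph_2$.
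\end{proof}

Countable support restricts us to $\mathfrak c=\aleph_2$, which leaves the following open.

\begin{quest}
Is $\aleph_1<\mathfrak s<\mathfrak s_\omega$ consistent? Can $\mathfrak s_\omega$ be larger than $\mathfrak s^+$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{Abraham} U. Abraham, \emph{Proper forcing}, in: Handbook of Set Theory, Springer, 2010, 333--394.

\bibitem{BJ} T. Bartoszy\'nski and H. Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem{Blass} A. Blass, \emph{Combinatorial cardinal characteristics of the continuum}, in: Handbook of Set Theory, Springer, 2010, 395--489.

\bibitem{Brendle} J. Brendle, \emph{Around splitting and reaping}, Comment. Math. Univ. Carolin. 39 (1998), 269--279.

\bibitem{CS} T. Carlson and S. Simpson, \emph{A dual form of Ramsey's theorem}, Adv. Math. 53 (1984), 265--290.

\bibitem{Dow} A. Dow, \emph{Two classes of Fr\'echet--Urysohn spaces}, Proc. Amer. Math. Soc. 108 (1990), 241--247.

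\bibitem{Goldstern} M. Goldstern, \emph{Tools for your forcing construction}, in: Set Theory of the Reals, Israel Math. Conf. Proc. 6 (1993), 305--360.

\bibitem{JS} J. Ihoda (H. Judah) and S. Shelah, \emph{Souslin forcing}, J. Symbolic Logic 53 (1988), 1188--1207.

\bibitem{KW} A. Kamburelis and B. W\k{e}glorz, \emph{Splittings}, Arch. Math. Logic 35 (1996), 263--277.

\bibitem{Laver} R. Laver, \emph{On the consistency of Borel's conjecture}, Acta Math. 137 (1976), 151--169.

\bibitem{LSV} A. Louveau, S. Shelah and B. Veli\v{c}kovi\'c, \emph{Borel partitions of infinite subtrees of a perfect tree}, Ann. Pure Appl. Logic 63 (1993), 271--281.

\bibitem{Mathias} A. R. D. Mathias, \emph{Happy families}, Ann. Math. Logic 12 (1977), 59--111.

\bibitem{MRS} H. Mildenberger, D. Raghavan and J. Stepr\=ans, \emph{Splitting families and complete separability}, Canad. Math. Bull. 57 (2014), 119--124.

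\bibitem{Schilhan} J. Schilhan, \emph{Universal domination and idealized forcing}, arXiv:2608.18964, 2026.

\bibitem{Shelah} S. Shelah, \emph{Properness without elementaricity}, J. Appl. Anal. 10 (2004), 169--289.

\bibitem{Spinas} O. Spinas, \emph{Analytic countably splitting families}, J. Symbolic Logic 69 (2004), 101--117.

\end{thebibliography}

\end{document}
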